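# Markov Perfect Equilibrium, Asynchronous Moves and Monotonicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies the existence of Markov perfect equilibria in asynchronous games with a continuum of actions, such as the alternating-move model of Maskin and Tirole and oligopoly with Calvo pricing. We prove that every two-player game with compact action spaces and continuous payoffs has a stationary Markov perfect equilibrium, at every discount factor and without noise or public randomization. With scalar actions, increasing or decreasing differences, and one-signed externalities, each reaction function can be taken monotone, and deterministic except at one endpoint. The equilibrium can be taken pure when those endpoints are never best replies. The restriction to two players cannot be dropped. For every $n\ge3$ and every discount factor, we construct a supermodular game with polynomial payoffs on $[-1,1]^n$ that has no Markov perfect equilibrium, even in mixed or nonstationary strategies. The results are applied to Cournot and Bertrand competitions.

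## 1 Introduction

Games in which players revise their actions at different times are a basic model of short-run commitment in industrial organization and macroeconomics. Cyert and DeGroot (1970) introduced the alternating-move duopoly. Maskin and Tirole (1987, 1988a, 1988b) developed its infinite-horizon version and made Markov perfect equilibrium the standard solution concept. They solved the quantity game with quadratic payoffs, a quantity game with large fixed costs, and the price game on a finite grid. More recently, Wang and Werning (2022) built a theory of monetary transmission on the Markov equilibria of an oligopoly in which prices are revised at Poisson dates, as in Calvo (1983).

The foundations of this model, however, are incomplete. With finitely many actions, an equilibrium exists by Fink (1964) and Takahashi (1964). With a continuum of actions, the state space is uncountable and each move determines the next state exactly. The general existence theorems for stochastic games then do not apply, as they require noise in the transitions.

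A simple example shows the difficulty. One player chooses $x\in[-1,1]$, and her rival replies with $y\in[-1,1]$. Their payoffs are $y-|x|$ and $xy$. The rival plays the sign of $x$ and is indifferent at $x=0$. By choosing a small positive $x$, the first player gets almost $1$. Hence she has no best reply at all unless the rival answers $x=0$ with $y=1$. In an infinite-horizon game such ties are endogenous, and a Markov strategy must break each of them in the same way after all histories. This raises a basic question: does an asynchronous game with continuous payoffs have a Markov perfect equilibrium? To our knowledge, the question has been open even for a Cournot duopoly with general concave demand.

We show that the answer depends on the number of players. With three or more players, it is negative. In Example 1, a single tie would have to be broken in two opposite ways. Theorem 1 shows that this game has no Markov perfect equilibrium, although it is supermodular and its payoffs are polynomials. A variant has no stationary equilibrium under Poisson timing.

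With two players, the answer is positive. Theorem 2 establishes a stationary equilibrium for arbitrary compact action spaces and continuous payoffs, under either timing, and it also allows fixed costs. The proof takes limits of the *graphs* of the continuation values in finite games, and then constructs strategies that deliver the upper boundary of the limit graph.

Applied work usually calls for deterministic reaction functions. Theorem 3 provides them when actions are scalar, payoffs have increasing or decreasing differences, and each player's payoff is monotone in the rival's action. Randomization is then needed at no more than one state for each player, and a boundary condition removes it altogether. Example 2 shows that some such condition is necessary. Neither concavity nor a restriction on discounting is needed for pure equilibria in the Cournot duopoly of Section 4.

Our paper is related to the literature on alternating-move games. Dana and Montrucchio (1986) studied how complicated the equilibrium dynamics can be. It is well known that equilibrium reaction functions, when they exist, are monotone under strictly increasing or decreasing differences; see Maskin and Tirole (1987) and Vives (2005). We supply the existence result. One step in the analysis of Example 1 uses the argument of Lagunoff and Matsui (1997) that asynchronous moves select the best outcome of a pure coordination game.

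A second line of work concerns stochastic games; see Amir (2003) for a survey. Escobar (2013) worked with countable state spaces. Nowak and Raghavan (1992), Curtat (1996), Duggan (2012), and He and Sun (2017) allowed uncountable state spaces but required smoothing in the transitions. In particular, He and Sun (2017) covered a stochastic version of the Maskin–Tirole price game with finitely many prices. Levy (2013) gave a deterministic game of perfect information without stationary equilibria. Our counterexample lies in a much narrower class, in which the state is simply the list of standing actions.

The paper also draws on the theory of continuous games of perfect information. Harris (1985) and Hellwig and Leininger (1987) proved the existence of history-dependent subgame-perfect equilibria, and Hellwig and Leininger (1988) studied Markov strategies in this setting. Peleg and Yaari (1973) showed that ties can destroy Markov equilibria. Our limit argument is indebted to the finite approximations of Hellwig, Leininger, Reny and Robson (1990), to the endogenous tie-breaking of Simon and Zame (1990), and to the use of monotone, upper semicontinuous policies in bequest games by Leininger (1986) and Ray (1987). None of these papers gives stationary equilibria for long-lived players who move in turn.

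Section 2 describes the model. Section 3 contains the counterexamples and the existence theorems. Section 4 treats Cournot and Bertrand competitions, and Section 5 concludes. The proofs are in the appendix.

## 2 Asynchronous Games

The words "increasing" and "decreasing" are used in the weak sense. An asynchronous game has the following ingredients.

- There are $n\ge2$ players. Player $i$'s action space $X_i$ is a nonempty compact metric space.
- Player $i$ receives a flow payoff $u_i$, a bounded Borel function of the current action profile.
- The game starts from a given profile. An action stays in force until its owner revises it, and all past moves are observed.
- Under **cyclic timing**, player $(t \bmod n)+1$ revises her action in period $t=0,1,\ldots$, after which flow payoffs are received. Player $i$'s discount factor is $\delta_i\in(0,1)$. For $n=2$, this is the alternating-move game.
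- Under **Poisson timing**, time is continuous and the players revise at the jumps of independent Poisson processes with rates $\lambda_i>0$. Player $i$'s discount rate is $r_i>0$.
- A strategy assigns, in a Borel measurable way, a lottery over $X_i$ to each history at which player $i$ moves.

When a player moves, her own expiring action has no further effect on payoffs. Following Maskin and Tirole (1988a, 2001), her *state* is therefore the list of the other players' current actions.

**Definition 1.**
1. A strategy is *Markov* if it depends only on the date and the state. It is *stationary* if it depends only on the state.
2. A (stationary) *Markov perfect equilibrium* is a subgame-perfect equilibrium in (stationary) Markov strategies. Deviations to arbitrary strategies are allowed.

When $n=2$, let $j$ denote the rival of $i$. We write $u_i(x,y)$ with the own action $x\in X_i$ first, and $\sigma_i(\cdot\mid y)$ for a stationary strategy. The two timings have the same recursive form. Put

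$$(\alpha_i,\gamma_i)=(\delta_i,\ \delta_i^2)\qquad\text{or}\qquad(\alpha_i,\gamma_i)=\Big(\frac{\lambda_j}{r_i+\lambda_i},\ \frac{\lambda_i\lambda_j}{(r_i+\lambda_i)(r_i+\lambda_j)}\Big)$$

under cyclic and Poisson timing, respectively. In both cases, $\alpha_i>0$ and $0<\gamma_i<1$.

**Lemma 1.** *Let $n=2$, let $\sigma$ be a stationary profile, and let $V_i\colon X_j\to\mathbb R$ be bounded and Borel. Define*

$$G_i(x)=\int\big[\alpha_iu_i(x,y)+\gamma_iV_i(y)\big]\,\sigma_j(dy\mid x).\tag{1}$$

*Suppose that for $i=1,2$ and all $y\in X_j$,*

$$V_i(y)=\max_{x\in X_i}\big[u_i(x,y)+G_i(x)\big],\quad\text{and }\sigma_i(\cdot\mid y)\text{ is concentrated on the maximizers.}\tag{2}$$

*Then $\sigma$ is a stationary Markov perfect equilibrium.*

Up to a positive factor, $V_i(y)$ is player $i$'s value when she moves at state $y$. The maximizers in (2) are called her *best replies*.

## 3 Main Results

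Section 3.1 shows that continuity does not guarantee an equilibrium when there are three or more players. Section 3.2 proves that it does when there are two. Section 3.3 turns to monotone and pure strategies.

### 3.1 Games with three or more players

**Example 1.** Let $n\ge3$, and consider cyclic timing with a common discount factor $\delta$. Every action space is $[-1,1]$. Call players $1$, $n-1$ and $n$ by the names $A$, $B$ and $C$, and denote their actions by $x$, $y$ and $z$. Their payoffs are

$$u_A=xz-(1-z^2)(M+Kyz),\qquad u_B=yz,\qquad u_C=xz-M(1-z^2).\tag{3}$$

Any other player $k$ has action $w_k$ and payoff $-w_k^2$. Let $K=n/\big(\delta^{n-1}(1-\delta^2)\big)$, and take $M$ so large that $\theta=K/M$ satisfies

$$\delta(1+\theta)<1-\theta.\tag{4}$$

The cross partial derivative of each payoff with respect to the own action and any other action is nonnegative. Thus the stage game is supermodular.

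In any equilibrium, $C$ plays the sign of $x$. Player $B$ wants to match $C$, so she also follows the sign of $x$ when the standing value of $z$ is small. If that value is $-\delta$, then $A$ wants $x$ to be low and $y$ to be high. As in the example of the introduction, she has a best reply only if $B$ answers $x=0$ with $y=1$. If the standing value is $\delta$, she has a best reply only if $B$ answers $x=0$ with $y=-1$. But a higher standing value of $z$ can only push $B$ upward.

**Theorem 1.**
1. *For every $n\ge3$ and $\delta\in(0,1)$, the game in Example 1 has no Markov perfect equilibrium.*
2. *Consider Poisson timing with three players and common rates $\lambda$ and $r$. If $\lambda/r$ is sufficiently small, there is a supermodular stage game with polynomial payoffs on $[-1,1]\times\{-1,1\}\times[-1,1]$ for which no stationary Markov perfect equilibrium exists.*

**Remark 1.** Example 1 has a pure subgame-perfect equilibrium by Harris (1985), and each of its finite discretizations has a stationary Markov perfect equilibrium. The failure comes from combining a continuum of actions with the requirement that strategies depend only on payoff-relevant information.

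### 3.2 Games with two players

With two players, the continuation value $G_i$ depends only on the action that player $i$ has just chosen. We will show that this rules out the conflict in Example 1. We allow discontinuities in the own action in order to cover fixed costs.

**Assumption 1.** For $i=1,2$, $u_i(x,y)=v_i(x,y)+\varphi_i(x)$, where $v_i$ is continuous and $\varphi_i$ is bounded and upper semicontinuous.

**Theorem 2.** *Let $n=2$. Under Assumption 1 and either timing, a stationary Markov perfect equilibrium exists. In this equilibrium, the values $V_i$ are continuous and each player uses at most two actions at each state. If the game is symmetric, the equilibrium can be taken symmetric.*

**Remark 2.** The proof also justifies computation on grids. Suppose that payoffs are continuous, and take any stationary equilibria of finite games whose action sets become dense. Along a subsequence, their values $V_i$ converge uniformly to the values of a stationary equilibrium of the original game. By Theorem 1, no such statement holds for three players.

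### 3.3 Monotone equilibria in pure strategies

We continue with $n=2$ and impose an order structure.

**Definition 2.** A function $u$ of two real variables has *increasing differences* if $u(x',y)-u(x,y)$ is increasing in $y$ whenever $x'>x$. It has *decreasing differences* if $-u$ has increasing differences.

**Assumption 2.** Each $X_i$ is a compact interval. Each $u_i$ is continuous and has either increasing differences ($s_i=1$) or decreasing differences ($s_i=-1$).

**Assumption 3.** Each $u_i(x,y)$ is either increasing in $y$ for all $x$ ($p_i=1$) or decreasing in $y$ for all $x$ ($p_i=-1$).

The signs may differ across players. A stationary strategy $\sigma_j$ is *monotone* if $s_j(y'-y)\ge0$ whenever $x<x'$, $y\in\operatorname{supp}\sigma_j(\cdot\mid x)$ and $y'\in\operatorname{supp}\sigma_j(\cdot\mid x')$. Define

$$e_i=\max X_i\ \text{ if }p_is_j=1,\qquad e_i=\min X_i\ \text{ if }p_is_j=-1.$$

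By moving toward $e_i$, player $i$ shifts the rival's reaction in her own favor. In Cournot competition $e_i$ is the largest output, and in Bertrand competition it is the highest price.

The next condition says that $e_i$ is dominated by a sufficient margin. Let $\omega_i=\max_{x,y,y'}|u_i(x,y)-u_i(x,y')|$. Let $\beta_i=\delta_i$ under cyclic timing and $\beta_i=\lambda_j/(r_i+\lambda_j)$ under Poisson timing.

**Assumption 4.** For $i=1,2$, some action $\hat x_i$ satisfies $u_i(\hat x_i,y)-u_i(e_i,y)>\beta_i\omega_i$ for all $y$.

**Theorem 3.** *Let $n=2$, and suppose that Assumptions 2 and 3 hold. Under either timing:*
1. *There is a stationary Markov perfect equilibrium in monotone strategies in which each player $j$ acts deterministically at every state other than $e_i$.*
2. *If neither $e_1$ nor $e_2$ is a best reply at any state in that equilibrium, then there is a stationary Markov perfect equilibrium in pure monotone strategies. This is the case under Assumption 4.*

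The intuition is as follows. Suppose that player $j$ is indifferent at a state $x\ne e_i$. By moving slightly toward $e_i$, player $i$ can secure nearly the resolution of the tie that she likes best. A lottery at $x$ can therefore play no role. At $e_i$ there is no room to move, and the exception is real.

**Example 2.** Two players alternate, with a common discount factor $\delta$. Player 1 chooses $x\in[0,1]$ and player 2 chooses $y\in[0,1]$. Their payoffs are

$$u_1=x\big(y-\tfrac12\big)+\frac{y-x(1-x)}{\delta},\qquad u_2=y(x-2)+\frac{\tfrac32x-y(1-y)}{\delta}.$$

Assumptions 2 and 3 hold with all signs positive. Player 2 wants to play high only if this induces player 1 to play high. But if she is willing to play high at $x=1$, then player 1 plays high regardless.

**Claim 1.** *For all sufficiently small $\delta$, Example 2 has no stationary Markov perfect equilibrium in pure strategies.*

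## 4 Applications to Cournot and Bertrand Competitions

The results in this section hold under both timings.

**Cournot competition.** Firm $i$ chooses an output in $[0,K]$ and earns $u_i(x,y)=xP(x+y)-c_i(x)$.

**Corollary 1.**
1. *If $P$ is continuous and each $c_i$ is bounded and lower semicontinuous, then a stationary Markov perfect equilibrium exists.*
2. *Suppose that $P\colon\mathbb R_+\to\mathbb R$ is $C^2$ with $P'<0$ and $P'(Q)+QP''(Q)\le0$, and that each $c_i\colon\mathbb R_+\to\mathbb R_+$ is continuous with $c_i(0)=0$. For every sufficiently large $K$, there is a pure stationary Markov perfect equilibrium with decreasing reaction functions. From any initial state, its outputs converge to a pair $(q_1,q_2)$ such that $u_i(q_i,q_j)\ge u_i(x,q_j)$ for all $x\in[q_i,K]$.*

Part 2 extends the existence result of Maskin and Tirole (1987) from quadratic payoffs to nonlinear demand and arbitrary, possibly nonconvex, continuous costs. As with quadratic payoffs, the price in part 2 is not truncated at zero. Truncated demand and fixed costs are covered by part 1.

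**Bertrand competition.** Firm $i$ has unit cost $c_i$, chooses a price in $[c_i,K_i]$, and earns $u_i(x,y)=(x-c_i)D_i(x,y)$. Under Poisson timing, this is a duopoly with Calvo pricing.

**Corollary 2.** *Suppose that each $D_i$ is continuous.*
1. *A stationary Markov perfect equilibrium exists.*
2. *If each $D_i$ is increasing in $y$ and each $u_i$ has increasing differences, there is such an equilibrium with increasing strategies in which a firm randomizes only when its rival charges the ceiling price. Under Assumption 4, the equilibrium can be taken pure.*
3. *Suppose that the firms are identical, that the conditions on demand and differences in part 2 hold on $[c,\infty)^2$, and that $(p-c)D(p,p)\to-\infty$ as $p\to\infty$. Then a pure stationary equilibrium with increasing strategies exists for every sufficiently large common ceiling $K$.*

Part 1 covers logit and CES demand on compact ranges of positive prices. Part 3 covers $D(x,y)=a-bx+dy$ with $b>d\ge0$, as well as its nonlinear variants.

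## 5 Conclusion

This paper determines for which numbers of players compactness and continuity guarantee a Markov perfect equilibrium in asynchronous games. They do for two players, and they do not for three or more. In a duopoly, the usual order conditions further yield monotone reaction functions that are deterministic away from one endpoint.

Two questions remain. Our existence theorem does not cover homogeneous-good price competition on a continuum, where payoffs are discontinuous in the rival's action. In addition, our counterexample leaves room for existence with three or more firms under particular demand systems.

## Appendix A

We use two results from Aliprantis and Border (2006).

- **Compactness** (Theorem 3.85). The nonempty compact subsets of a compact metric space form a compact space under the Hausdorff metric. If $E^m\to E$ in this metric, then every point of $E$ is the limit of a sequence of points $a^m\in E^m$, and every cluster point of such a sequence belongs to $E$.
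- **Measurable maximum theorem** (a case of Theorem 18.19). Let $S$ be a correspondence between compact metric spaces with nonempty values and closed graph, and let $H$ be continuous. Then $x\mapsto\arg\max_{y\in S(x)}H(x,y)$ has a Borel selection.

### A.1 Proof of Lemma 1

Fix $\sigma_j$. Player $i$ then faces a discounted dynamic program with bounded rewards. It suffices to exhibit a bounded solution of its Bellman equation in which $\sigma_i$ attains the maximum (Blackwell, 1965). Under cyclic timing, (1)–(2) is that equation.

Under Poisson timing, put $\hat V=V_i/(r_i+\lambda_j)$, $W=G_i/\lambda_j$, and

$$U(x,y)=\frac{u_i(x,y)+\lambda_i\hat V(y)+\lambda_jW(x)}{r_i+\lambda_i+\lambda_j}.$$

By (2), $\max_xU(x,y)=\hat V(y)$, with the same maximizers. By (1), $\int[u_i(x,y)+\lambda_i\hat V(y)]\,\sigma_j(dy\mid x)=(r_i+\lambda_i)W(x)$, so $\int U(x,y)\,\sigma_j(dy\mid x)=W(x)$. Therefore

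$$(r_i+\lambda_i+\lambda_j)U(x,y)=u_i(x,y)+\lambda_i\max_{x'}U(x',y)+\lambda_j\int U(x,y')\,\sigma_j(dy'\mid x),$$

which is the Bellman equation. ∎

### A.2 Proof of Theorem 1

Define the flow losses $\ell_A=1-u_A$ and $\ell_C=1-u_C=1-xz+M(1-z^2)\ge0$. Since $|\ell_A-\ell_C|\le K(1-z^2)\le\theta\ell_C$, we have

$$(1-\theta)\ell_C\le\ell_A\le(1+\theta)\ell_C.\tag{5}$$

The same bounds hold for expected discounted losses.

**Proof of part 1.** Suppose that a Markov perfect equilibrium exists. Every player other than $A$, $B$ and $C$ chooses $0$ whenever she moves. Put $S=1+\delta+\cdots+\delta^{n-2}>1$.

**Step 1.** *If $A$ moves when $|z|=1$, she chooses $x=z$, and $A$ and $C$ have zero loss from then on.*

Let $L<\infty$ be the supremum of $A$'s continuation loss over all dates at which she moves and all states with $|z|=1$. If she chooses $x=z$, her loss is zero for the $n-1$ periods before $C$ moves. At that point $C$ could keep $z=x$. By (5), $C$'s equilibrium loss is thus at most $\delta L/(1-\theta)$, and $A$'s loss from that date is at most $(1+\theta)\delta L/(1-\theta)$. Hence

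$$L\le\delta^n\frac{1+\theta}{1-\theta}L.$$

By (4), $L=0$, and the assertion follows.

**Step 2.** *Player $C$ chooses $z=\operatorname{sign}x$ if $x\neq0$, and $z\in\{-1,1\}$ if $x=0$.*

These are exactly the actions that minimize her current loss, which then equals $1-|x|$. By Step 1, they also make all her later losses zero.

**Step 3.** *Player $B$'s reply.*

Fix a date at which $A$ moves, and consider $B$'s next move. Let $z_0\in\{-\delta,\delta\}$ be the standing action of $C$. The other players' actions $w_k$ are now $0$. By choosing $y$, player $B$ obtains

$$yz_0+\delta Q(x,y),$$

where $Q$ is her continuation payoff at $C$'s move. Because $z_0$ is not part of $C$'s state, $Q$ does not depend on $z_0$.

Let $x\ne0$ and $s=\operatorname{sign}x$. By Steps 1 and 2, $C$ and then $A$ choose $s$, whatever $y$ is. Thus $B$'s state at her following move does not depend on $y$, and $Q(x,y)=Ssy+\text{constant}$. Since $\delta S>|z_0|$, player $B$ chooses $y=s$.

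**Step 4.** *Player $A$'s best reply.*

At the fixed date, let $z_0=-\delta$. Let $\bar y(x)$ be the mean of $B$'s reply to $x$. The action $z_0$ stays in force for $n-1$ periods, and $B$'s new action is in force in the last of them. In the next period $A$'s loss is $1-|x|$, and afterwards it is zero. Since $\delta^{n-1}(1-\delta^2)K=n$, her total loss equals, up to a constant,

$$J(x)=\delta Sx-\delta^{n-1}|x|-n\,\bar y(x).$$

There are three cases.

- For $x>0$, $J(x)=(\delta S-\delta^{n-1})x-n$. This exceeds $-n$ and tends to $-n$ as $x\downarrow0$.
- For $x<0$, $J(x)\ge n-\delta S-\delta^{n-1}>0$.
- Finally, $J(0)=-n\bar y(0)$.

So $A$ has an optimal lottery only if $\bar y(0)=1$. That is, $B$ chooses $y=1$ when $(x,z_0)=(0,-\delta)$.

The payoffs are unchanged when $(x,y,z)$ is replaced by $(-x,-y,-z)$. The same argument therefore shows that, at the same date, $B$ chooses $y=-1$ when $(x,z_0)=(0,\delta)$. Optimality of these two choices requires

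$$-\delta+\delta Q(0,1)\ge\delta+\delta Q(0,-1)\quad\text{and}\quad-\delta+\delta Q(0,-1)\ge\delta+\delta Q(0,1).$$

Adding them gives $-2\delta\ge2\delta$, a contradiction. ∎

**Proof of part 2.** Put $\delta=3\lambda/(r+3\lambda)$. Observed at the revision dates, the game is a discrete-time game with discount factor $\delta$ in which each period's mover is drawn uniformly and independently.

Let $\kappa=\sqrt\delta$. Use $u_A$ and $u_C$ from (3), with $K=1/\big(\delta^2\kappa(1-\kappa^2)\big)$ and with $M$ satisfying (4). Let $y\in\{-1,1\}$ and $u_B=yz^3$. Suppose that a stationary equilibrium exists. The constants implicit in $O(\cdot)$ are absolute, and $\delta$ is small.

**Step 1.** Let $L$ be the supremum of $A$'s continuation loss, just before a mover is drawn, over all profiles with $x=z=\pm1$. If $B$ is drawn, this loss is at most $\delta L$. The same is true if $A$ is drawn, since she can keep $x$. If $C$ is drawn, she can keep $z$, so (5) bounds $A$'s loss by $(1+\theta)\delta L/(1-\theta)$. By (4), $L=0$. Thus, when $A$ moves and $|z|=1$, she chooses $x=z$, and both losses vanish from then on.

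**Step 2.** When $C$ moves at $x$, her flow loss is at least $1-|x|$ until $A$'s next move, whose date is exogenous. It is nonnegative afterwards. By Step 1, she attains these bounds by always choosing some $z\in\{-1,1\}$ with $xz=|x|$. Hence she makes such a choice in equilibrium. Let $m(x,y)$ be its mean.

**Step 3.** Let $B$ move at $(x,z_0)$ with $|z_0|=\kappa$. Her flow payoffs are bounded by $1$, and $\kappa^3=\delta^{3/2}$. Her payoff from $y$ is therefore

$$yz_0^3+\tfrac{\delta}{3}\,y\,m(x,y)+O(\delta^2).$$

It follows that she chooses $y=\operatorname{sign}x$ for $x\ne0$. At $x=0$, her gain from choosing $1$ rather than $-1$ is larger at $z_0=\kappa$ than at $z_0=-\kappa$, by the amount $4\delta^{3/2}+O(\delta^2)>0$.

**Step 4.** Let $A$ move in period $0$ at $(y_0,-\kappa)$, and let $\tau$ be the period of $C$'s first move. Her loss is the expectation of

$$\sum_{t\ge0}\delta^t(1-x_tz_t)+\sum_{t<\tau}\delta^t\big[(1-\kappa^2)M-\delta^{-2}y_t\big].$$

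The term in $M$ does not depend on her choice $x$. Let $\bar y(x)$ be the mean of $B$'s reply at $(x,-\kappa)$. Then

$$\mathbb E\sum_{t<\tau}\delta^ty_t=y_0+\tfrac\delta3\big(y_0+\bar y(x)\big)+O(\delta^2).$$

Up to a constant, her loss is thus $-\bar y(x)/(3\delta)+O(1)$. Since $\bar y(x)=1$ for $x>0$, any optimal $x$ satisfies $\bar y(x)>0$. This excludes $x<0$.

For $x>0$, the replies of $C$, and those of $B$ before $\tau$, do not depend on $x$. From $\tau$ on, $A$'s loss does not depend on $y$, and it vanishes once she moves. Let $\tau_A$ be the period of her next move. Her loss is then affine on $(0,1]$, with slope

$$-\mathbb E\sum_{t<\tau_A}\delta^tz_t=\kappa+O(\delta)>0.$$

This excludes $x>0$. Hence $x=0$ is optimal and $\bar y(0)>0$, so $y=1$ is optimal for $B$ at $(0,-\kappa)$. Symmetrically, $y=-1$ is optimal at $(0,\kappa)$. This contradicts Step 3. ∎

### A.3 Proof of Theorem 2

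The proof has three steps. Step 1 solves finite games. Step 2 passes to the limit in the graphs of their continuation values and of their strategies. Step 3 constructs equilibrium strategies from these limits.

For later use, Steps 1 and 2 allow $v_i$ to be replaced in the $m$-th game by a continuous function $v_i^m$, where $v_i^m\to v_i$ uniformly. For Theorem 2, take $v_i^m=v_i$. Put $\psi_i=(1+\alpha_i)\varphi_i$.

**Step 1.** The graph of $\varphi_i$ is a separable metric space. We can therefore choose finite sets $X_i^m\subseteq X_i$ such that every $x\in X_i$ is the limit of points $x^m\in X_i^m$ with $\varphi_i(x^m)\to\varphi_i(x)$.

Consider the game with action sets $X_i^m$ and payoffs $v_i^m+\varphi_i$. Given $\sigma_j$, equations (1)–(2) define a contraction in $V_i$, whose fixed point is continuous in $\sigma_j$. The correspondence of strategies $\sigma_i$ concentrated on best replies thus has nonempty convex values and a closed graph. By Kakutani's theorem, (1)–(2) has a solution $(\sigma^m,V^m)$. Writing $F_i^m=\varphi_i+G_i^m$, we have

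$$V_i^m(y)=\max_{x\in X_i^m}\big[v_i^m(x,y)+F_i^m(x)\big],\tag{6}$$

$$F_i^m(x)=\psi_i(x)+\int\big[\alpha_iv_i^m(x,y)+\gamma_iV_i^m(y)\big]\,\sigma_j^m(dy\mid x).\tag{7}$$

Since $\gamma_i<1$, the functions $V_i^m$ and $F_i^m$ are bounded uniformly in $m$.

**Step 2.** Pass to a subsequence along which, for both players, the finite sets

$$\{(x,F_i^m(x)):x\in X_i^m\}\quad\text{and}\quad\{(y,x):y\in X_j^m,\ x\in\operatorname{supp}\sigma_i^m(\cdot\mid y)\}$$

converge in the Hausdorff metric. Denote the first limit by $\Gamma_i$, and regard the second as the graph of a correspondence $S_i$ from $X_j$ to $X_i$. Because the grids become dense, $\Gamma_i$ has a nonempty section over every $x$, and $S_i$ has nonempty values. Define

$$F_i(x)=\max\{f:(x,f)\in\Gamma_i\},\qquad V_i(y)=\max_{(x,f)\in\Gamma_i}\big[v_i(x,y)+f\big]=\max_{x\in X_i}\big[v_i(x,y)+F_i(x)\big].$$

Since $\Gamma_i$ is compact, $F_i$ is upper semicontinuous and $V_i$ is continuous. By (6) and the uniform continuity of $v_i$,

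$$\max_{y\in X_j^m}|V_i^m(y)-V_i(y)|\to0.$$

Let $H_i(x,y)=\alpha_iv_i(x,y)+\gamma_iV_i(y)$, which is continuous.

**Lemma 2.**
1. *Every $x\in S_i(y)$ maximizes $v_i(\cdot,y)+F_i$.*
2. *For every $x\in X_i$,*

$$\psi_i(x)+\min_{y\in S_j(x)}H_i(x,y)\ \le\ F_i(x)\ \le\ \psi_i(x)+\max_{y\in S_j(x)}H_i(x,y).\tag{8}$$

*Proof.* For part 1, take $(y^m,x^m)\to(y,x)$ with $x^m\in\operatorname{supp}\sigma_i^m(\cdot\mid y^m)$. Then

$$F_i^m(x^m)=V_i^m(y^m)-v_i^m(x^m,y^m)\to V_i(y)-v_i(x,y).$$

This limit lies in the section of $\Gamma_i$ over $x$, so it is at most $F_i(x)$. Hence $x$ is a maximizer.

For the upper bound in (8), take $x^m\in X_i^m$ with $(x^m,F_i^m(x^m))\to(x,F_i(x))$. Choose $y^m\in\operatorname{supp}\sigma_j^m(\cdot\mid x^m)$ at which the integrand in (7) is at least its mean. Along a subsequence, $y^m\to y\in S_j(x)$, and the integrand at $y^m$ converges to $H_i(x,y)$. As $\psi_i$ is upper semicontinuous, $F_i(x)\le\psi_i(x)+H_i(x,y)$.

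For the lower bound, take $x^m\in X_i^m$ with $x^m\to x$ and $\psi_i(x^m)\to\psi_i(x)$. Choose $y^m$ in the support at which the integrand is at most its mean. Along a subsequence, $y^m\to y\in S_j(x)$ and $F_i^m(x^m)\to f\le F_i(x)$. By (7), $f\ge\psi_i(x)+H_i(x,y)$. ∎

**Step 3.** Choose Borel selections $y^+(x)$ and $y^-(x)$ that respectively maximize and minimize $H_i(x,\cdot)$ on $S_j(x)$. Let $h^+(x)$ and $h^-(x)$ be the corresponding values, and put

$$\pi(x)=\frac{F_i(x)-\psi_i(x)-h^-(x)}{h^+(x)-h^-(x)},$$

with $\pi(x)=1$ when $h^+(x)=h^-(x)$. The function $\pi$ is Borel, and it takes values in $[0,1]$ by (8). Let $\sigma_j(\cdot\mid x)$ put probability $\pi(x)$ on $y^+(x)$ and the remainder on $y^-(x)$. Then

$$F_i(x)=\psi_i(x)+\int H_i(x,y)\,\sigma_j(dy\mid x)\quad\text{for all }x.\tag{9}$$

Carry out this construction for both players. Equation (9) says that $F_i=\varphi_i+G_i$, where $G_i$ is given by (1). The definition of $V_i$ and part 1 of Lemma 2 then give (2). By Lemma 1, $\sigma$ is a stationary Markov perfect equilibrium.

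In a symmetric game, use the same grids for both players, apply Kakutani's theorem to a single strategy, and make the same selections for both players. ∎

### A.4 Proof of Theorem 3

Apply Steps 1 and 2 of Appendix A.3 with $\varphi_i=0$, $v_i=u_i$, and

$$v_i^m(x,y)=u_i(x,y)+s_i\,xy/m.$$

**Step 1.** *The correspondences $S_j$ are monotone.*

In the $m$-th game, let $y$ and $y'$ be best replies of player $j$ at states $x<x'$. Adding the two optimality conditions cancels the continuation values and gives

$$v_j^m(y',x')-v_j^m(y,x')\ge v_j^m(y',x)-v_j^m(y,x).$$

Since $s_jv_j^m$ has strictly increasing differences, $s_j(y'-y)\ge0$. Passing to the limit, we obtain

$$x<x',\quad y\in S_j(x),\quad y'\in S_j(x')\quad\Longrightarrow\quad s_j(y'-y)\ge0.\tag{10}$$

**Step 2.** *Proof of part 1.*

We construct $\sigma_j$ for each $j$ separately. By reversing the order of $X_j$, of $X_i$, or of both, we may assume that $p_i=s_j=1$, so that $e_i=\max X_i$. The function $V_i$ is a maximum of increasing functions. Hence $H_i(x,y)$ is increasing in $y$.

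Let $R_j(x)=\max S_j(x)$, which is increasing by (10). Fix $x<e_i$. The upper bound in (8) gives $F_i(x)\le H_i(x,R_j(x))$. For $x'>x$, the lower bound in (8), together with (10), gives $F_i(x')\ge H_i(x',R_j(x))$. Since $F_i$ is upper semicontinuous,

$$F_i(x)\ge\limsup_{x'\downarrow x}F_i(x')\ge H_i(x,R_j(x)).$$

Thus (9) holds at every $x<e_i$ if player $j$ chooses $R_j(x)$ with certainty. At $e_i$, use the lottery from Step 3 of Appendix A.3. The resulting profile satisfies (1)–(2), and it is monotone by (10).

**Step 3.** *Proof of part 2.*

With the orientation of Step 2, replace player $j$'s lottery at $e_i$ by the action $\min S_j(e_i)$. Do this for both players. The change weakly lowers $G_i(e_i)$ and leaves $G_i$ unchanged elsewhere. Since $e_i$ was never a best reply, $V_i$ and all best replies remain the same. The new profile therefore satisfies (1)–(2). It is pure, and it is monotone by (10).

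Finally, suppose that Assumption 4 holds, and let $\Delta=\min_y[u_i(\hat x_i,y)-u_i(e_i,y)]>\beta_i\omega_i$. By (2), $|V_i(y)-V_i(y')|\le\omega_i$ for all $y$ and $y'$. By (1),

$$G_i(\hat x_i)-G_i(e_i)\ge\alpha_i(\Delta-\omega_i)-\gamma_i\omega_i.$$

At every state, $\hat x_i$ thus outperforms $e_i$ by at least $(1+\alpha_i)\Delta-(\alpha_i+\gamma_i)\omega_i$. This is positive, because $(\alpha_i+\gamma_i)/(1+\alpha_i)=\beta_i$ under both timings. ∎

### A.5 Proof of Claim 1

Suppose that $(R_1,R_2)$ is a pure stationary equilibrium. Its values satisfy (1)–(2) and are $O(1/\delta)$. Both $R_i$ are increasing, because both payoffs have strictly increasing differences. After dropping terms that do not depend on the mover's choice, the two objectives are

$$x\big(y-\tfrac12\big)+R_2(x)-\big(1+\tfrac1\delta\big)x(1-x)+O(\delta),$$

$$y(x-2)+\tfrac32R_1(y)-\big(1+\tfrac1\delta\big)y(1-y)+O(\delta).$$

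Every best reply is therefore either *low* (within $O(\delta)$ of $0$) or *high* (within $O(\delta)$ of $1$). The comparisons below hold up to $O(\delta)$.

At $x\le1/4$, a high $y$ gives player 2 at most $-1/4$, while $y=0$ gives at least $0$. So $R_2$ is low on $[0,1/4]$.

**Case 1: $R_2(1)$ is low.** Then $R_2$ is low everywhere. Hence $R_1$ is low on $[0,1/4]$, and $R_1(1)$ is high. At $x=1$, player 2 gets $1/2$ from $y=1$ and at most $0$ from a low action, a contradiction.

**Case 2: $R_2(1)$ is high.** At every state, player 1 gets at least $1/2$ from $x=1$ and at most $0$ from a low action. Hence $R_1$ is high everywhere. At $x=1$, player 2 gets $3/2$ from $y=0$ and at most $1/2$ from a high action, again a contradiction. ∎

### A.6 Proofs of Corollaries 1 and 2

Part 1 of each corollary is a case of Theorem 2, and part 2 of Corollary 2 is a case of Theorem 3. In the remaining parts, each firm has an action with identically zero profit, namely zero output or a price equal to cost. Then (1)–(2) gives $\inf V_i\ge\gamma_i\inf V_i$, so $V_i\ge0$.

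**Proof of Corollary 1, part 2.** We have $P'(x+y)+xP''(x+y)\le0$, so Assumptions 2 and 3 hold with $s_i=p_i=-1$ and $e_i=K$. Since $QP'(Q)$ is decreasing, $P(Q)\le P(1)+P'(1)\log Q$ for $Q\ge1$. Thus $QP(Q)\to-\infty$, and $\Pi=\max_{Q\ge0}QP(Q)$ is finite.

As $u_i\le\Pi$, equations (1)–(2) give

$$V_i\le\frac{(1+\alpha_i)\Pi}{1-\gamma_i},\qquad G_i\le\frac{(\alpha_i+\gamma_i)\Pi}{1-\gamma_i}.$$

These bounds do not depend on $K$, whereas $u_i(K,y)\le KP(K)\to-\infty$. For large $K$, the action $K$ therefore yields a negative value and is never a best reply. Theorem 3 gives a pure equilibrium $(R_1,R_2)$ with decreasing reaction functions.

Successive reactions satisfy $x^{k+1}=R_i(y^k)$ and $y^{k+1}=R_j(x^{k+1})$. Since $R_j\circ R_i$ is increasing, both sequences are monotone. They converge to some $q_i$ and $q_j$. Taking limits in (1)–(2), and using the continuity of $V_i$, gives

$$V_i(q_j)=(1+\alpha_i)u_i(q_i,q_j)+\gamma_iV_i(q_j).$$

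If $x>q_i$, then $R_j(x)\le R_j(x^k)$ for large $k$, so $R_j(x)\le q_j$. Both $u_i$ and $V_i$ are decreasing in the rival's output. Hence (2) gives

$$V_i(q_j)\ge(1+\alpha_i)u_i(x,q_j)+\gamma_iV_i(q_j).$$

Comparing the two displays completes the proof. ∎

**Proof of Corollary 2, part 3.** Here $e_i=K$. Let $\Pi=2\max_{p\ge c}u(p,p)$, which is finite. By increasing differences, joint profit satisfies

$$u(x,y)+u(y,x)\le u(x,x)+u(y,y)\le\Pi.$$

The two continuation values thus sum to at most $\Pi/(1-\delta)$ under cyclic timing, and to at most $\Pi/r$ under Poisson timing.

When firm $j$ moves, its value is nonnegative, and firm $i$'s value is $G_i/\delta$ or $G_i/\lambda$, respectively. Hence $G_i\le\delta\Pi/(1-\delta)$ or $G_i\le\lambda\Pi/r$. On the other hand, $u(K,y)\le u(K,K)\to-\infty$. For large $K$, the ceiling is never a best reply, and Theorem 3 applies. ∎
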